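# A proof of the approach to typicality in weakly coupled many-body lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical studies indicate that the eigenstates of generic lattice systems place small subsystems in thermal equilibrium. We prove this for $N$ identical $q$-level subsystems, weakly coupled to their nearest neighbors through a single randomly chosen matrix. With overwhelming probability, every eigenstate away from the ends of the spectrum gives a prescribed local observable its micro-canonical value. The error can be made smaller than any given inverse power of $N$, with $q$ and the inverse coupling only polynomial in $N$. The result holds in any spatial dimension, with open or periodic boundaries, and gives thermalization on average over a polynomial time. We also prove that the exponential decay of atypicality inferred numerically for spin-1 chains cannot persist: for almost every interaction in that ensemble the atypicality is at least of order $1/N$.

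## I. Introduction

Almost every pure state in an energy shell of a large system is locally indistinguishable from the micro-canonical state [1]. Such states are called *typical*. The eigenstate thermalization hypothesis (ETH) asserts that the eigenstates of a generic many-body Hamiltonian are among them [2]. Counting cannot establish this, because a lattice Hamiltonian has very few parameters compared with the dimension $D$ of its Hilbert space.

Dubey, Silvestri, Finn, Vinjanampathy and Jacobs [3] studied the question numerically. They took weakly coupled spin chains with interaction $\sum_j A_j\otimes A_{j+1}$, where the same random matrix $A$ acts on every site. For up to eleven spin-1 systems, the root-mean-square deviation from typicality fell as $D^{-0.2}$, and they inferred exponential decay with length. Later simulations also support the ETH for local Hamiltonians [4].

The rigorous results are of two kinds.

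- **All eigenstates, non-local randomness.** The *strong* ETH is proved for Wigner, band and permutation-invariant random matrices [5], and for translation-invariant spin systems whose random interaction acts on all spins at once [6]. A version for macroscopic observables holds after a small random perturbation of the whole Hilbert space [7].
- **Local Hamiltonians, most eigenstates.** The *weak* ETH holds for periodic, translation-invariant lattices [8]. It gives a root-mean-square deviation $O(N^{-1/2})$, allows exponentially many atypical eigenstates, and holds for integrable systems too.

Thermalization under local Hamiltonians has also been proved for particular classes of initial states [9].

Here we prove the strong ETH, for diagonal matrix elements, for nearest-neighbor Hamiltonians of the form used in [3]. To our knowledge it is the first such proof for a geometrically local interacting system that covers the observables that require energy transport. The number of random parameters can be polynomial in $N$. The price is that the subsystems must grow, and the coupling shrink, with $N$. A number of qubits per subsystem proportional to $\log N$ is enough.

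The mechanism can be outlined briefly. A subsystem with a random coupling operator acts as a reservoir for whatever it touches. An entropy argument shows that no stationary state can sustain a violation of detailed balance with this reservoir. Every subsystem plays this role for its neighbors, and detailed balance on all bonds leaves only the micro-canonical state.

Several tools come from earlier work. A single random-matrix reservoir was studied by Lebowitz and Pastur [10]. Gaussian matrices were bounded through Fock-space operators by Bandeira *et al.* [11]. Our replacement of a random matrix by a free operator is a form of strong convergence [12], carried out with Popescu's Poisson kernel [13]. The factorization in Section III C is related to Lehner's [14]. The use of entropy production follows [15], and the final coupling argument follows [16].

Section II defines the measure of atypicality. Section III describes the systems, then states and proves the results. Section IV concludes.

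## II. A measure of atypicality

Let $H_0=\sum_{i=1}^N J_i$, where $J$ is the Hamiltonian of one subsystem, scaled to have spectrum in $[0,1]$. Let $H$ be $H_0$ plus an interaction of strength $g$. The micro-canonical state $\rho_E$ is the uniform mixture of the eigenstates of $H_0$ with energies within $g$ of $E$.

In [3] the levels of $J$ are equally spaced and $g\to0$. The eigenstates are then those of the interaction restricted to an eigenspace, or *sector*, of $H_0$. The atypicality $\delta_{\rm rms}$ is the root-mean-square, over these eigenstates and over sites, of the difference between the level populations and their micro-canonical values.

We use a worst-case measure. Fix $0<e_0<1/2$ and put $\eta=g^4$. For an observable $O$ define
$$
\delta_{\max}(O)=\sup\big|\langle\psi|O|\psi\rangle-\mathrm{Tr}\,\rho_EO\big| . \tag{1}
$$
The supremum is over $e_0\le E/N\le1-e_0$ and all unit vectors with $\|(H-E)\psi\|\le\eta$. It includes every eigenstate in this energy range, so no assumption about degeneracies is needed.

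This measure also controls the dynamics. Let $Q_E$ project onto $|H-E|\le\eta$. Comparing matrix elements in the eigenbasis of $H$ gives
$$
\int\frac{\sin^2\eta t}{\pi\eta t^2}\,e^{iHt}Oe^{-iHt}\,dt=\frac1{2\eta}\int Q_EOQ_E\,dE .
$$
Take any initial state $\psi$ whose energies lie at least $\eta$ inside the above range. Its expectation of $O$, averaged in this way over times of order $g^{-4}$, is within $\delta_{\max}(O)$ of the micro-canonical value averaged with weight $\|Q_E\psi\|^2/2\eta$.

## III. Analytical results

Place the subsystems on a graph of bounded degree in which $i$ and $i+1$ are always neighbors. Chains, rings and rectangular lattices in any dimension can be numbered in this way. The Hamiltonian is
$$
H=\sum_iJ_i+g\sum_{\langle i,j\rangle}A_iA_j . \tag{2}
$$
The same $q\times q$ matrix $A$ acts on every site. It is drawn from the Gaussian unitary ensemble with $\mathbb E|A_{\alpha\beta}|^2=1/q$.

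We assume that $J$ has a smooth density of states $\nu$, in the following sense.

- The probability density $\nu$ is $C^3$ on $\mathbb R$, log-concave, and zero outside $[0,1]$. On $[0,1]$ it satisfies $\nu(x)\ge c_0[x(1-x)]^{C_0}$.
- For every $x$, the fraction of levels of $J$ below $x$ is within $C_0q^{-c_0}$ of $\int_0^x\nu$.

An example with equally spaced levels is the rescaled total $J_z$ of five large spins.

**Theorem 1.** *Fix $\nu,c_0,C_0,e_0$, the degree bound and an integer $s\ge1$. There are $c,C>0$ such that the following holds whenever $q\ge C$, $N\ge s+2$ and $q^{-c}\le g\le1$. Let $O$ be independent of $A$ and be either*

*(a) a function $h(J_1,\dots,J_N)$ with $|h|\le1$ and $|h(x)-h(x')|\le\sum_i|x_i-x_i'|$, or*

*(b) a product of operators of norm at most one on any $s$ sites.*

*Then, with probability at least $1-\exp(-q^c)$,*
$$
\delta_{\max}(O)\le C\,(N\log q)^C g^{\,c}. \tag{3}
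$$

Take $g=q^{-c}$. For any $K$, a sufficiently high power $q=N^{K'}$ gives $\delta_{\max}=O(N^{-K})$. If $\log q\propto N$, the atypicality is exponentially small in $N$. The interaction is essential, since eigenstates of $H_0$ can miss the thermal value of $J_i$ by an amount of order one.

Theorem 1 is proved in Sections III A–E. Section III F treats the spin-1 chain.

### A. Conventions

Since $\delta_{\max}\le2$, we may assume that $g$ is small and that $N\log q\le g^{-c_1}$, with $c_1>0$ as small as we wish. It then suffices to bound $\delta_{\max}$ by a positive power of $g$. Put
$$
w=Ng,\qquad \varepsilon=(N\log q)^{1/2}g^{1/12}.
$$
The symbol $\lesssim$ hides constants, and "poly" denotes a quantity bounded by a fixed power of $1/g$. We choose the exponent in $g\ge q^{-c}$ last, so that every such quantity below is less than $\min(q^{1/100},q^{c_0/2})$. Errors of size ${\rm poly}\cdot q^{-1/4}$ are called negligible.

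Divide $[0,1]$ into $\lceil g^{-13}\rceil$ equal intervals, and move each level of $J$ to the midpoint of its interval. This changes $H$ and $h(J_1,\dots,J_N)$ by at most $Ng^{13}\ll\eta$. We use the rounded $J$ from now on, but leave $\rho_E$ unchanged.

Write $J=\sum_xx\Pi_x$ and $p_x=\mathrm{Tr}\,\Pi_x/q$. Then $p_x\ge1/{\rm poly}$, and every Lipschitz operator-valued function $\phi$ satisfies
$$
\Big\|\sum_xp_x\phi(x)-\int\nu\phi\Big\|\lesssim g^{13}\,{\rm Lip}\,\phi . \tag{4}
$$
The transform $\hat\nu(t)=\int\nu(x)e^{-itx}dx$ obeys $\int(1+|t|)|\hat\nu|\,dt<\infty$.

Let $\tau_k$ be the normalized partial trace over site $k$. For an energy $E\in[0,N]$ and neighbors $j,k$, define
$$
\sigma=\nu\Big(E-\sum_{i\ne j}J_i\Big),\qquad r=(\nu*\nu)\Big(E-\sum_{i\ne j,k}J_i\Big).
$$
By (4), $\tau_k(\sigma)=r+O(g^{13})$.

We use two classes of operators, both independent of $A$.

- $\mathcal D$ consists of functions of $J_1,\dots,J_N$ with norm $O(1)$.
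- $\mathcal P$ consists of sums or integrals of tensor products of single-site contractions, with coefficients of total modulus $O(1)$.

Both contain $\sigma$ and $r$, the second by Fourier transformation.

### B. The interaction as a bosonic field

The square-integrable functions of $A$ form a bosonic Fock space, whose vacuum is the constant function. Multiplication by $A_l$ becomes
$$
A_l=a_l+a_l^\dagger,\qquad a_l^\dagger=q^{-1/2}\sum_{\alpha,\beta}b^\dagger_{\alpha\beta}\,|\alpha\rangle\langle\beta|_l ,
$$
with canonical bosons $b_{\alpha\beta}$. Let $\mathcal F_n$ be the space with at most $n$ bosons, tensored with the lattice Hilbert space. Its elements are the vector-valued polynomials in $A$ of degree at most $n$.

For a matrix $X$ on site $l$, and for $k\ne l$,
$$
\big\|\big(a_lXa_l^\dagger-\tau_l(X)\big)\big|_{\mathcal F_n}\big\|\le \frac nq\|X\|,\qquad [a_l,a_k^\dagger]=\frac{{\rm SWAP}_{lk}}q,\qquad [a_l,a_k]=0. \tag{5}
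$$
These follow by normal ordering. In the first, the remainder is $q^{-1}\sum b^\dagger_{\alpha'\beta'}b_{\alpha\beta}X_{\alpha\alpha'}|\beta\rangle\langle\beta'|$. This is $q^{-1}$ times a sum, over the bosons present, of $X^T\otimes{\rm SWAP}$. In particular, $a_l$ and $a_l^\dagger$ have norm at most $(1+n/q)^{1/2}$ on $\mathcal F_n$.

**Lemma 1.** *Let $K(A)$ be a Hermitian operator on the lattice, polynomial in $A$ of degree at most four. Let $n\ge q^{1/4}$. Suppose the compression of $K$ to $\mathcal F_n$ lies between $-\lambda$ and $\mu$, where $\lambda,\mu>0$ and $\lambda,1/\mu\le{\rm poly}$. Then $K(A)\le2\mu$ except with probability $\exp(-nq^{-1/20})$.*

*Proof.* Let $p=\lfloor n/4\rfloor$. Applying $K+\lambda$ to the vacuum $p$ times never leaves $\mathcal F_n$. Hence $\mathbb E\,\mathrm{Tr}(K+\lambda)^{2p}\le q^N(\lambda+\mu)^{2p}$. Markov's inequality bounds the probability by $q^N[(\lambda+\mu)/(\lambda+2\mu)]^{2p}$. ∎

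For example, $\|A\|\le3$ except with probability $\exp(-q^{2/5})$.

**Lemma 2.** *Let $X_0,X_1,X_2$ all lie in $\mathcal D$ or all lie in $\mathcal P$. For any sites $l,k$ put*
$$
Z=X_0A_lX_1A_kX_2-\delta_{lk}X_0\tau_k(X_1)X_2 .
$$
*Except with probability $\exp(-q^{2/5})$, all vectors $\xi$ satisfy*
$$
|\langle\xi|Z|\xi\rangle|\lesssim\sqrt w\,\langle\xi|1+(H_0-E)^2/w^2|\xi\rangle . \tag{6}
$$

*Proof.* It suffices to prove (6) on $\mathcal F_n$ with $n=\lceil\sqrt q\rceil$. Lemma 1 then applies to ${\rm Re}(uZ)-C\sqrt w[1+(H_0-E)^2/w^2]$ for $u=\pm1,\pm i$. By linearity, we may take elements of $\mathcal P$ to be single tensor products.

Let $R=w(H_0-E+iw)^{-1}$, and normalize so that $\xi=R\xi'$ with $\|\xi'\|=1$. By (4), $\|\tau_l(RR^\dagger)\|\lesssim w$. The same bound holds for $\tau_l(XRR^\dagger X^\dagger)$ with $X$ in either class. For a tensor product this uses $\tau_l(X_l\Pi_xX_l^\dagger)\le p_x$, where $X_l$ is the factor on site $l$. Expanding in the $\Pi_x$ of site $l$ and using (5) gives $\|a_lXRR^\dagger X^\dagger a_l^\dagger\|\lesssim w$. Therefore
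$$
\|a_lX\xi\|\lesssim\sqrt w . \tag{7}
$$

By (7), we may replace $A_lX_1A_k$ by $a_lX_1a_k^\dagger$ at a cost $O(\sqrt w)$. For $l=k$, (5) finishes the proof.

For $l\ne k$, commute $a_l$ past $a_k^\dagger$, with negligible error. If $X_1$ is a tensor product, (7) bounds what remains. If $X_1\in\mathcal D$, write $X_1=\sum_x\Pi_xX^{(x)}$, with $\Pi_x$ on site $k$ and $X^{(x)}$ on the other sites. What remains is the vector $\sum_x\Pi_xa_k^\dagger a_lX^{(x)}X_2\xi$. By (5) and (7), its squared norm is $\lesssim\sum_x(p_x+n/q)w\lesssim w$. ∎

### C. An ideal subsystem enforces detailed balance

We first replace one subsystem by an idealized one. An *ideal subsystem* is a Hilbert space with orthogonal projectors $\Pi_x$ that sum to one, and an operator $S$ with $S^\dagger\Pi_xS=p_x$ for all $x$. Its Hamiltonian is $J=\sum_xx\Pi_x$.

Let $H_{\rm r}$ and $B$ be arbitrary Hermitian operators on the rest of the system, with $\|B\|\lesssim1$. The rest has dimension $D_{\rm r}\le q^N$. Put
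$$
\hat H=H_{\rm r}+J+gB(S+S^\dagger),\qquad \sigma_{\rm r}=\nu(E-H_{\rm r}).
$$

**Lemma 3.** *If $\|\psi\|\le1$ and $\|(\hat H-E)\psi\|\le\eta$, then $\psi=v+\zeta$ with $\|\zeta\|\le2$ and*
$$
\|(H_{\rm r}+J-E)\zeta\|+\|\sigma_{\rm r}^{1/2}B\zeta\|\lesssim g .
$$
*Moreover, every operator $y$ on the rest satisfies*
$$
|\langle v|\,y\sigma_{\rm r}B-B\sigma_{\rm r}y\,|v\rangle|\lesssim\varepsilon\|y\| .
$$

*Proof. Step 1: the self-energy.* For a matrix $\Sigma$ on the rest, define
$$
\Omega=E+i\eta-H_{\rm r}-\Sigma,\qquad M_x=(\Omega-x)^{-1},\qquad m=\sum_xp_xM_x .
$$
Apply Brouwer's theorem on the set ${\rm Im}\,\Sigma\le0$, $\|\Sigma\|\le g^2\|B\|^2/\eta$. It gives a solution of $\Sigma=g^2BmB$. Let $\gamma={\rm Im}\,\Omega\ge\eta$.

We have $M_x=-i\int_0^\infty e^{it(\Omega-x)}dt$ and $\|e^{it\Omega}\|\le e^{-\eta t}$. By (4),
$$
m=-i\int_0^\infty\hat\nu(t)e^{it\Omega}dt+O(g^5).
$$
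Thus $\|m\|\lesssim1$ and $\|\Sigma\|\lesssim g^2$. Duhamel's formula then gives
$$
m=m_0(E-H_{\rm r})+O(g^2),\qquad m_0(x)=-i\int_0^\infty\hat\nu(t)e^{itx}dt . \tag{8}
$$
The function $m_0$ is Lipschitz, and ${\rm Im}\,m_0=-\pi\nu$. Similarly, for any $Y$ on the rest,
$$
\Big\|\sum_xp_xM_xYM_x\Big\|\lesssim\|Y\|\Big(\int_0^\infty\!\!\int_0^\infty|\hat\nu(t+t')|\,dt\,dt'+g^{13}\eta^{-3}\Big)\lesssim\|Y\| . \tag{9}
$$

*Step 2: incoming and outgoing parts.* Let $L=gBS$, $M_+=\sum_xM_x\Pi_x$ and $M_-=M_+^\dagger$. The identity $M_\pm\gamma M_\mp=-{\rm Im}\,M_+$ and the defining property of $S$ give
$$
L^\dagger M_\pm\gamma M_\mp L=\gamma-\eta,\qquad (1-L^\dagger M_\pm)(M_\pm^{-1}-L)=E\pm i\eta-\hat H .
$$
Define
$$
u_\pm=\gamma^{-1}(M_\pm^{-1}-L)\psi,\qquad v_\pm=M_\mp Lu_\pm .
$$
Then $u_+-u_-=2i\psi$. The factorization gives $\gamma u_\pm-L^\dagger M_\pm\gamma u_\pm=e_\pm$, where $e_\pm=(E\pm i\eta-\hat H)\psi$ has norm at most $2\eta$. Expanding the square,
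$$
\|\gamma^{1/2}(u_\pm-v_\pm)\|^2=2\,{\rm Re}\langle e_\pm|u_\pm\rangle-\eta\|u_\pm\|^2\le4\eta .
$$
Hence $\|u_\pm\|\le4$ and $\|u_\pm-v_\pm\|\le2$. By (8), $\gamma=\pi g^2B\sigma_{\rm r}B+O(g^4)$, so
$$
\|\sigma_{\rm r}^{1/2}B(u_\pm-v_\pm)\|\lesssim g . \tag{10}
$$
Also $M_\mp^{-1}v_\pm=Lu_\pm$ implies $\|(H_{\rm r}+J-E)v_\pm\|\lesssim g$. The same bound holds for $\psi$.

Set $v=(v_+-v_-)/2i$ and $\zeta=\psi-v$. The claims about $\zeta$ follow. By (9), the cross terms satisfy $|\langle v_+|Y|v_-\rangle|\lesssim g^2\|Y\|$. It remains to show that
$$
\|\sigma_{\rm r}B\rho-\rho B\sigma_{\rm r}\|_1\lesssim\varepsilon , \tag{11}
$$
where $\rho$ is the unnormalized reduced state of $v_\pm$ on the rest. We treat $v_-$. For $v_+$, exchange $\Omega$ and $m$ with their adjoints.

*Step 3: entropy production.* Let $\rho'$ be the reduced state of $u_-$. Then $\rho=g^2\sum_xp_xM_xB\rho'BM_x^\dagger$, and therefore
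$$
\Omega\rho-\rho\Omega^\dagger=g^2\big(B\rho'Bm^\dagger-mB\rho'B\big). \tag{12}
$$

Cut the real line into intervals $I$ of length $\theta=g^{1/3}$, with a uniformly random offset. Two points at distance $d$ are separated with probability at most $d/\theta$. For some offset, then, the vector $\sum_I1_I(H_{\rm r})1_I(E-J)v_-$ is within $O(\sqrt{g/\theta})=O(\theta)$ of $v_-$. Its reduced state commutes with every $1_I(H_{\rm r})$. Hence $\rho$ is within $O(\theta)$ in trace norm of
$$
\bar\rho=\sum_I1_I(H_{\rm r})\,\rho\,1_I(H_{\rm r})+\theta\,\mathbb 1/D_{\rm r}.
$$

In $m_0(E-H_{\rm r})$, round the eigenvalues of $H_{\rm r}$ to the midpoints of the intervals and subtract $i\theta$. Call the result $\bar m$, and let $\bar\sigma=-{\rm Im}\,\bar m\ge\theta$. Then $\bar m$ commutes with $\bar\rho$, and $\|m-\bar m\|+\|\bar\sigma-\pi\sigma_{\rm r}\|\lesssim\theta$.

Let $G=\log\bar\rho-\log\bar\sigma$, so that $\|G\|\lesssim N\log q$. It commutes with $\bar\rho$ and with each $1_I(H_{\rm r})$. Consequently
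$$
\mathrm{Tr}\,G[H_{\rm r},\rho]=\mathrm{Tr}\,G[H_{\rm r},\bar\rho]=0 .
$$
This exact cancellation removes the dynamics of the rest, whatever it is.

Multiply (12) by $G/g^2$ and take the trace. Replace $m$ by $\bar m$ and, in the remaining terms on the left, $\rho$ by $\bar\rho$. This gives
$$
\mathrm{Tr}(\bar\rho GB\bar\sigma B)=\mathrm{Tr}(\rho'B\bar\sigma^{1/2}G\bar\sigma^{1/2}B)+O(\theta\|G\|).
$$
By (10), $\|\bar\sigma^{1/2}B(u_--v_-)\|\lesssim\sqrt\theta$. So $\rho'$ can be replaced by $\bar\rho$ at a cost $O(\sqrt\theta\|G\|)$. In a joint eigenbasis of $\bar\rho$ and $\bar\sigma$, the result is
$$
\frac12\sum_{\alpha,\beta}|B_{\alpha\beta}|^2(\bar\rho_\alpha\bar\sigma_\beta-\bar\rho_\beta\bar\sigma_\alpha)\log\frac{\bar\rho_\alpha\bar\sigma_\beta}{\bar\rho_\beta\bar\sigma_\alpha}\lesssim\sqrt\theta\,N\log q=\varepsilon^2 .
$$
Since $(x-x')\log(x/x')\ge4(\sqrt x-\sqrt{x'})^2$, the operator
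$$
X=\bar\rho^{1/2}B\bar\sigma^{1/2}-\bar\sigma^{1/2}B\bar\rho^{1/2}
$$
has Hilbert–Schmidt norm $O(\varepsilon)$. Finally,
$$
\bar\rho B\bar\sigma-\bar\sigma B\bar\rho=\bar\rho^{1/2}X\bar\sigma^{1/2}+\bar\sigma^{1/2}X\bar\rho^{1/2},
$$
and (11) follows from the Cauchy–Schwarz inequality. ∎

### D. Detailed balance on the lattice

We now transfer Lemma 3 to the Hamiltonian (2), in which all sites share one finite matrix $A$.

**Lemma 4.** *Let $j,k$ be neighbors. Let $f$ lie in $\mathcal D$ or $\mathcal P$ and act trivially on site $j$, and put $F=rfr$. Except with probability $\exp(-q^{1/6})$, every unit vector with $\|(H-E)\psi\|\le3\eta$ satisfies*
$$
\big|\langle Fr-\tau_k(\sigma F)\rangle\big|\lesssim\varepsilon . \tag{13}
$$

*Proof.* Let $B$ be the sum of $A_l$ over the neighbors $l$ of $j$, so that $H=H_{\rm r}+J_j+gBA_j$. Put
$$
y=FA_k=rfA_kr,\qquad Y=y\sigma B-B\sigma y .
$$
When $\|A\|\le3$ we have $\|(H_0-E)\psi\|\lesssim w$. Lemma 2 then gives $\langle Y\rangle=\langle Fr-\tau_k(\sigma F)\rangle+O(\sqrt w)$. We must therefore bound $\langle Y\rangle$.

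*Step 1: site $j$ ideal.* Call $A$ good if $\|A\|\le3$ and (6) holds for $Z=A_k\sigma B-r$. This fails with probability $O(e^{-q^{2/5}})$. Since $Z$ acts trivially on site $j$, (6) holds with $J_j$ replaced by any of its eigenvalues. It therefore also holds when site $j$ is replaced by an ideal subsystem.

For good $A$, apply Lemma 3 and note that $\|\sigma-\sigma_{\rm r}\|\lesssim w$. The remainder $\zeta$ obeys $\|\sigma B\zeta\|+\|(H_0-E)\zeta\|\lesssim w$. So (6) gives $\langle\zeta|r|\zeta\rangle\lesssim\sqrt w$. Each term of $Y$ and of $Y^\dagger$ ends in $r$ or in $\sigma B$. Hence $\|Y\zeta\|+\|Y^\dagger\zeta\|\lesssim w^{1/4}\le\varepsilon$.

It follows that $|\langle\psi|Y|\psi\rangle|\lesssim\varepsilon$ for every vector allowed in Lemma 3. Define
$$
K={\rm Re}(uY)-C\varepsilon\big[1+(H-E)^2/\eta^2\big],\qquad u=\pm1,\pm i,
$$
and let $\hat K$ be the same operator with site $j$ ideal. By rescaling $\psi$, we have shown that $\hat K\le0$ for good $A$, provided $C$ is large enough.

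*Step 2: comparison with the real site.* Let $n=\lceil q^{1/4}\rceil$, and restrict all operators to $\mathcal F_{n+5}$. Put
$$
T_x=p_x^{-1/2}\Pi_xa_j^\dagger,\qquad \Delta=1-\sum_xT_xT_x^\dagger,
$$
with $\Pi_x$ on site $j$. By (5), $T_x^\dagger T_{x'}=\delta_{xx'}(1+O(d))$, where $d={\rm poly}\cdot n/q$. Thus $\Delta^2-\Delta$ and $\Delta T_x$ are $O(d)$.

For a finite word $\mathbf x=x_1\cdots x_t$, write $T_{\mathbf x}=T_{x_1}\cdots T_{x_t}$. Define
$$
U\xi=\sum_{\mathbf x}|\mathbf x\rangle\otimes\Delta T_{\mathbf x}^\dagger\xi ,
$$
where the $|\mathbf x\rangle$ are orthonormal and include the empty word $\emptyset$. Only words of length at most $n+5$ contribute. The column operator $(T_x^\dagger)_x$ has norm $1+O(d)$, so its iterates up to this length are bounded by a constant. The sum $\sum_{\mathbf x} T_{\mathbf x}\Delta T_{\mathbf x}^\dagger$ telescopes to one. Hence $U^\dagger U=1+O(nd)$.

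Let $S_x$ prepend the letter $x$ to a word, and set
$$
S=\sum_x\sqrt{p_x}\,S_x,\qquad \hat\Pi_x=S_xS_x^\dagger+|\emptyset\rangle\langle\emptyset|\otimes\Pi_x .
$$
These operators make the word space, together with site $j$, into an ideal subsystem. The map $U$ has three intertwining properties.

1. Exactly, $U\Pi_x=\hat\Pi_xU$ and $UT_x^\dagger=S_x^\dagger U$. Also $U$ commutes with operators on the other sites that do not depend on $A$.
2. We have $UT_x-S_xU=|\emptyset\rangle\otimes\Delta T_x+S_xU(T_x^\dagger T_x-1)=O(d)$.
3. For $l\ne j$, (5) shows that the commutators of $A_l$ with $(T_x^\dagger)_x$ and with $\Delta$ are $O(d)$. Summing over word lengths gives $UA_l-A_lU=O(n^2d)$.

Since $a_j^\dagger=\sum_x\sqrt{p_x}\,T_x$, these properties show that $\langle\xi|K|\xi\rangle-\langle U\xi|\hat K|U\xi\rangle$ is negligible for unit $\xi\in\mathcal F_n$.

The second expectation is an integral over $A$, and good $A$ contribute at most zero. The vector $U\xi$ is a polynomial in $A$ of degree at most $n$. Gaussian hypercontractivity [17] states that $\|P\|_{L^4}\le3^{n/2}\|P\|_{L^2}$ for such polynomials; it extends to vector values by Minkowski's inequality. The remaining $A$ therefore contribute at most ${\rm poly}\cdot3^{n/2}\exp(-q^{2/5}/4)$, which is negligible.

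Thus the compression of $K$ to $\mathcal F_n$ is at most $\varepsilon$. Lemma 1 gives $K(A)\le2\varepsilon$ with the required probability, and so $|\langle Y\rangle|\lesssim\varepsilon$. ∎

### E. From detailed balance to the micro-canonical state

Take a grid of spacing at most $\eta$ in $[e_0N,(1-e_0)N]$. Call a state *balanced at* a grid point $E$ if $\langle(H_0-E)^2\rangle\lesssim w^2$ and (13) holds for all the operators $f$ used below. These operators do not depend on $A$ or on the state, and there are only poly many. By a union bound, except with probability $\exp(-q^c)$, every vector in (1) is balanced at the nearest grid point.

The state $\rho_{E'}$ is also balanced at $E$ when $|E'-E|\le\eta$. Its marginal off site $j$ is proportional to $\sigma'=\tau_j(\Pi)/2g$, where $\Pi$ projects onto its energy shell. Our assumption on the levels gives $\|\sigma'-\sigma\|\lesssim g$. Cyclicity of the trace gives $\langle F\tau_k(\sigma')-\tau_k(\sigma'F)\rangle=0$, and (13) follows.

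It remains to prove that two states balanced at $E$ agree on $O$ up to a positive power of $g$.

*Observables of type (a).* Let $P_j$ be the classical update that keeps $t=x_j+x_{j+1}$ fixed and redraws $x_j$ with density proportional to $\nu(x_j)\nu(t-x_j)$. Log-concavity gives this family a monotone likelihood ratio in $t$. Under the quantile coupling, both new coordinates are therefore nondecreasing in $t$. The coupled update does not increase the distance $\sum_i|x_i-x_i'|$, so $P_j$ preserves the class (a).

Let $\chi$ be a smooth cutoff on scale $\theta$, equal to one on $[2\theta,2-2\theta]$ and zero outside $[\theta,2-\theta]$. We evaluate it at the same argument as $r$. On its support $1/r\lesssim\theta^{-C}$.

Let $\tilde h$ be $h$ with $x_j$ replaced by $E-\sum_{i\ne j}x_i$, truncated to $[0,1]$. Apply (13) with $k=j+1$ and $f$ proportional to $\chi\tilde h/r^3$. This gives
$$
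\big|\big\langle\chi\,[\tilde h-\tau_k(\sigma\tilde h)/r]\big\rangle\big|\lesssim\varepsilon\theta^{-C}.
$$
On the support of $\chi$, the bracket equals $h-P_jh$ up to $O(|H_0-E|+g^{13}\theta^{-C})$. Where $\chi<1$, we have $|h-P_jh|\le2\min(t,2-t)\lesssim\theta+|H_0-E|$. Taking $\theta$ to be a small power of $\varepsilon$, we obtain
$$
|\langle h-P_jh\rangle|\lesssim\theta+w+\varepsilon\theta^{-C}\lesssim\varepsilon^{c}. \tag{14}
$$

Let $P$ be the average of $P_1,\dots,P_{N-1}$. Couple two configurations with the same total energy, and put $d_j=\sum_{i\le j}(x_i-x_i')$. An update at $j$ replaces $d_j$ by a convex combination of $d_{j-1}$ and $d_{j+1}$. The mean weights are $1/2$, because the new $x_j$ has mean $t/2$. Each step of $P$ therefore multiplies the expectation of $\sum_j\sin(\pi j/N)|d_j|$ by at most
$$
1-\frac{1-\cos(\pi/N)}{N-1}.
$$

After $T=\lceil CN^3\log(N/g)\rceil$ steps, $P^Th$ is within $g$ of $\bar h(\sum_ix_i)$. Here $\bar h(E)$ is the average of $h$ in the invariant measure, which is $\prod_i\nu(x_i)$ conditioned on $\sum_ix_i=E$. As a limit of functions of class (a), $\bar h$ is 1-Lipschitz. Apply (14) to $h,Ph,\dots,P^{T-1}h$. If $c_1$ is small enough, then for some $c_2>0$
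$$
|\langle h\rangle-\bar h(E)|\lesssim T\varepsilon^c+w\lesssim g^{c_2}. \tag{15}
$$
This proves case (a).

*Observables of type (b).* Fix a set of $s$ sites. Consider sums or integrals of tensor products that have arbitrary contractions on these sites and factors $e^{it_iJ_i}$ on all others. Let $\|f\|_*$ be the infimum, over such representations, of $\sum|\text{coefficient}|\,(1+\max_i|t_i|)$. This norm is submultiplicative.

We show by induction on $s$ that two balanced states agree on $f$ within $O(g^{\kappa_s}\|f\|_*)$, for some $\kappa_s>0$. The case $s=0$ is (15).

Let $\|f\|_*\le1$. Choose a site $k$ in the set with a neighbor $j$ outside it. Multiply each term of $f$ on the right by $e^{it_j(E-H_0)}$. This changes $\langle f\rangle$ by $O(w)$, at most doubles $\|f\|_*$, and makes $f$ act trivially on site $j$.

Next we show that $\chi$ is nearly one. In the conditioned measure, $x_j+x_k$ has a log-concave density with mean $2E/N$. A nonnegative random variable $X$ with log-concave density satisfies $\Pr(X\le u\,\mathbb EX)\le Cu$ [18]. Apply this to $x_j+x_k$ and to $2-x_j-x_k$, and use (15). We find
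$$
\langle(1-\chi)^2\rangle\lesssim\theta+g^{c_2}/\theta .
$$

By the Cauchy–Schwarz inequality, we may now replace $f$ by $\chi f\chi$. Then (13), with $F=\chi f\chi/r$, gives
$$
\langle f\rangle=\big\langle\chi\,\tau_k(\sigma f)\,\chi/r\big\rangle+O\big((\theta+g^{c_2}/\theta)^{1/2}+\varepsilon\theta^{-C}\big).
$$
Here we used that $\chi$, $\chi/r$ and $\chi/r^2$ have $C^3$ norms $O(\theta^{-C})$ as functions of their argument. Fourier transformation bounds their norms $\|\cdot\|_*$ in the same way.

The operator on the right has arbitrary factors on only $s-1$ sites, and its norm $\|\cdot\|_*$ is $O(\theta^{-C})$. Two balanced states thus agree on it within $O(\theta^{-C}g^{\kappa_{s-1}})$. Taking $\theta$ to be a sufficiently small power of $g$ completes the induction, and the proof of Theorem 1. ∎

### F. The spin-1 chain

We now ask whether the exponential decay inferred in [3] can hold with $q$ fixed. That work used an open spin-1 chain in the sector of zero magnetization, with $A$ real, symmetric and zero on the diagonal. Its $\delta_{\rm rms}^2$ sums the squared deviations of two of the three populations. Write $\alpha=A_{+0}$, $\beta=A_{0-}$ and $\gamma=A_{+-}$.

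The following argument uses the overlap of an observable with the squared Hamiltonian, as Huang did for periodic systems [19].

**Theorem 2.** *Suppose $(\alpha^2+\beta^2)^2\ne2\gamma^4$, which holds for almost every $A$. Then there is $c(A)>0$ such that $\delta_{\rm rms}\ge c(A)/N$ for all large $N$ and every choice of eigenbasis.*

*Proof.* Let $V$ be the interaction restricted to the sector, and let $\langle\cdot\rangle$ be the normalized trace there. Let $p$ be the fraction of spins in level $0$, and put $X=p-\langle p\rangle$. The three population deviations sum to zero. Convexity over sites and the Cauchy–Schwarz inequality therefore give
$$
2\delta_{\rm rms}^2\ge\frac1D\sum_n\langle E_n|X|E_n\rangle^2\ge\frac{\langle XV^2\rangle^2}{\langle V^4\rangle}. \tag{16}
$$

Each bond term changes both of its spins. A product of four bond terms is thus traceless if one bond is disjoint from the other three. Hence $\langle V^4\rangle=O(N^2)$.

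For the same reason, only the squares of bond terms contribute to the diagonal of $V^2$. The pairs $(+,0)$, $(0,-)$, $(+,-)$ and $(0,0)$, in either order, contribute $\alpha^4$, $\beta^4$, $\gamma^4+\alpha^2\beta^2$ and $2\alpha^2\beta^2$ respectively.

Given $p$, each of the other two levels has fraction $(1-p)/2$, and the arrangement is uniformly random. The conditional mean of the diagonal of $V^2$ is then $N\phi(p)+O(1)$, where
$$
\phi(p)=p(1-p)(\alpha^4+\beta^4)+\tfrac12(1-p)^2(\gamma^4+\alpha^2\beta^2)+2p^2\alpha^2\beta^2 .
$$

The weight of $p$ is proportional to $1/\{(Np)!\,[(N(1-p)/2)!]^2\}$. Stirling's formula gives $\langle p\rangle\to1/3$, $N\langle X^2\rangle\to2/9$ and $\langle|X|^3\rangle=O(N^{-3/2})$. Therefore
$$
\langle XV^2\rangle\to\tfrac29\phi'(1/3)=\tfrac2{27}\big[(\alpha^2+\beta^2)^2-2\gamma^4\big]\ne0 ,
$$
and (16) gives the result. ∎

The fitted law $D^{-0.2}$ is thus a finite-size effect. This does not contradict the ETH: the populations depend on the interaction energy within a sector, and $\delta_{\rm rms}$ counts that dependence as atypicality.

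## IV. Conclusion

We have proved that a lattice of large, weakly coupled subsystems is typical for almost every choice of its nearest-neighbor coupling matrix. The statement covers every eigenstate away from the ends of the spectrum, and every superposition within an inverse-polynomial energy window. It therefore gives time-averaged thermalization in polynomial time from any initial state in that energy range. We have also shown that the atypicality of the spin-1 chains of [3] decays no faster than $1/N$.

Theorem 1 has limits. Its exponents are small, and we have not optimized them. It uses complex Hermitian couplings that exceed the level spacing of a subsystem, whereas [3] used real couplings far below that spacing. It controls any prescribed family of up to $\exp(q^c/2)$ observables at once, but not the trace distance between reduced states. The strong ETH with $q$ and $g$ fixed as $N\to\infty$ remains open.
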